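# Sharp configurations have strength at most eleven

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a sharp spherical configuration in dimension at least three has strength at most 11, the value attained by the Leech lattice. The cometric association schemes given by spherical $t$-designs with $s$ inner products and $t\ge 2s-2$ have at most seven classes. For an arbitrary $d$-class cometric scheme with first multiplicity at least three, we improve the classical bound $t\le 2d$ to $t\le d+O(\log d)$. The proofs are $p$-adic and uniform in the dimension.

## 1. Introduction

A finite set $X\subset S^{m-1}$ is a *$t$-design* if every polynomial of degree at most $t$ has the same average on $X$ as on the sphere. The largest such $t$ is its *strength*. Its *degree* $s$ is the number of inner products between distinct points.

Delsarte, Goethals and Seidel [DGS] proved that $t\le 2s$. They also proved that if $t\ge 2s-2$, then the inner products define an $s$-class cometric (Q-polynomial) association scheme. This is the classical source of cometric schemes that are not metric, the search for which motivates Van Dam, Martin and Muzychuk [DMM]. A conjecture of Bannai and Ito [BI, p. 312] predicts that primitive cometric schemes that are not metric have boundedly many classes.

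Designs with $t\ge 2s-1$ are called *sharp configurations*. They attain Levenshtein's bound [L] and are universally optimal [CK]. The strongest known one with $m\ge3$ consists of the minimal vectors of the Leech lattice, with $(t,s)=(11,6)$. See [BB] for a survey.

### Previous results

Assume $m\ge3$.

* **Tight designs.** These are the designs with $t=2s$, or with $t=2s-1$ and $X=-X$. Bannai and Damerell [BD] proved that they have $t\le11$.
* **Rationality.** Boyvalenkov, Nozaki and Safaei [BNS] proved that if $t\ge2s-2$ and $s\ge3$, then all inner products are rational, unless $X$ is the icosahedron. Sharp configurations with $s=3,4$ are studied in [BS].
* **Fixed dimension.** Martin and Williford [MW] proved that there are finitely many cometric schemes with a given first multiplicity $m$. They also showed that the splitting field of such a scheme has degree at most 2 over $\mathbb Q$.
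* **Metric schemes.** For schemes that are both metric and cometric, Suda [S] proved that the embedding in the first eigenspace has strength at most 8. Lansdown, Martin, Munemasa, Suda and Tanaka [LMMST] recently improved this to 5.

To my knowledge, no bound independent of $m$ was known for the strength of sharp configurations. For general $d$-class cometric schemes, I know of no dimension-free bound substantially better than $t\le2d$.

### New results

**Theorem 1.** *Let $X\subset S^{m-1}$, $m\ge3$, be a $t$-design of degree $s$.*

*(a) If $t\ge2s-1$, then $s\le6$ and $t\le11$.*

*(b) If $t\ge2s-2$, then $s\le7$. Hence $t\le11$ unless $(t,s)=(12,7)$.*

Part (a) is best possible. Part (b) shows that the construction of [DGS] cannot refute the Bannai–Ito conjecture.

**Theorem 2.**

*(a) A $t$-design in $S^{m-1}$, $m\ge2$, of degree $s$ with rational inner products satisfies*
$$t\le s+16\log_3s+7.$$

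*(b) Consider a $d$-class cometric scheme with first multiplicity at least 3. The strength $t$ of its embedding in the first eigenspace satisfies*
$$t\le d+40\log_3d+31.$$

*(c) If this scheme is Q-antipodal, then $\min(t,d-1)\le d/2+40\log_3d+31$.*

Theorem 2 follows from a statement about quadrature. Throughout, $K$ is a finite extension of $\mathbb Q_p$, with ring of integers $\mathcal O$, uniformizer $\pi$, valuation $v(\pi)=1$, and residue field of size $q$. Put $L(n)=\max_{1\le i\le n}v(i)$.

For positive rationals $A,B$, let $\mu_{A,B}$ be the probability measure on $[-1,1]$ proportional to $(1-x)^{A-1}(1+x)^{B-1}dx$. Its moments are rational, so we can integrate polynomials over $K$ against it.

**Theorem 3.** *Let $A,B$ be positive rationals in $\mathbb Z_p$. Suppose that distinct nodes $x_1,\dots,x_n\in K\setminus\{\pm1\}$ and weights $\lambda_i\in K^\times$ satisfy*
$$\sum_i\lambda_ig(x_i)=\int g\,d\mu_{A,B}\qquad(\deg g\le T).\tag{1}$$
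*Then $T\le n+(4q+4)L(n)+4q-6$.*

Over $\mathbb R$, Gaussian quadrature reaches $T=2n-1$. Interpolation always gives $T=n-1$, so the coefficient of $n$ in Theorem 3 is optimal.

**Sources of the method.** Section 2 is a form of Stieltjes' electrostatic description of zeros of orthogonal polynomials. The local analysis was suggested by Arkhipov and Karatsuba's work on $p$-adic power sums, and by the logarithmic loss in $p$-adic integration familiar from Dwork and Robba. Arithmetic obstructions for orthogonal and quasi-orthogonal polynomials were used earlier in [BD] and [SU].

## 2. From designs to differentials

Fix a point $a$ of a $t$-design $X$. For $\deg g\le t-1$, average $(1-x)g(x)$ over the values $x=\langle a,b\rangle$, $b\in X$. If $-a\notin X$, this gives (1) with rational weights and
$$n\le s,\qquad T=t-1,\qquad A=\tfrac{m+1}2,\qquad B=\tfrac{m-1}2.$$
If $-a\in X$, use $(1-x^2)g(x)$ instead. Then $n\le s-1$, $T=t-2$ and $A=B=\frac{m+1}2$.

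Now assume (1). Put
$$f=\prod_i(x-x_i),\qquad \sigma=x^2-1,\qquad \tau=A(x+1)+B(x-1).$$
Define a polynomial $W$ by
$$\frac W{f^2}=\sum_i\lambda_i\left(\frac{\sigma(x_i)}{(x-x_i)^2}+\frac{\tau(x_i)}{x-x_i}\right).\tag{2}$$
For a polynomial $g$, the residue of $gW/f^2$ at $x_i$ is $\lambda_i(\sigma g'+\tau g)(x_i)$. Integration by parts gives $\int(\sigma g'+\tau g)\,d\mu_{A,B}=0$. So these residues sum to zero when $\deg g<T$. Thus $W/f^2=O(x^{-T-1})$, that is,
$$\deg W\le e:=2n-1-T.$$
Comparing polar parts in (2), we get $W(x_i)\ne0$ and
$$\frac{W'}W-\frac{f''}{f'}=\frac\tau\sigma\quad\text{at every node.}\tag{3}$$
Equivalently, the differential
$$\Omega=(x-1)^{-A}(x+1)^{-B}\,\frac W{f^2}\,dx$$
has residue zero at every node. The fractional powers are expanded formally at the node, which determines them up to a constant factor. The vanishing of a residue does not depend on the coordinate.

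Regard $W$ as a binary form of degree $e$, so that it has exactly $e$ zeros on the projective line. Assign the *exponents* $A$, $B$ and
$$C=2+e-2n-A-B$$
to the points $1,-1,\infty$. Let $y$ be a Möbius coordinate that puts these points at $0,1,\infty$, in any order. If $Z,Z'$ are the exponents at $y=0,1$, then
$$\Omega=\text{const}\cdot y^{-Z}(1-y)^{-Z'}\,\widetilde W(y)\,\widetilde f(y)^{-2}\,dy,\tag{4}$$
where $\widetilde W,\widetilde f$ are the transformed binary forms.

We will show that a $p$-adic disc cannot contain many more nodes than zeros of $W$.

## 3. Clusters

We write $g_k$ for the coefficient of $x^k$ in $g$, and $\theta=x\,d/dx$.

**Definition.** A *cluster* is a triple $(Z,u,f)$ such that:

* $Z\in\mathbb Z_p$, and $u\in\mathcal O[[x]]$ is nonzero modulo $\pi$;
* $f=\prod_{i=1}^N(x-x_i)$, with distinct nonzero *nodes* $x_i\in\pi\mathcal O$;
* $x^{-Z}uf^{-2}dx$ has residue zero at each node, that is,
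$$xu'f'=u\,(Zf'+xf'')\quad\text{at each node.}\tag{5}$$

Let $\omega$ be the order of vanishing of $u\bmod\pi$. By Weierstrass preparation, $\omega$ is the number of zeros of $u$ of positive valuation in $\overline K$. The *excess* of the cluster is $\kappa=N-\omega$. The cluster is *regular* if $Z=0$. We order the nodes so that $v(x_1)\ge\dots\ge v(x_N)$.

There are two ways to restrict a cluster. In both, the unused factors of the differential are absorbed into $u$, which is then rescaled by a constant.

* **Zooming.** In the coordinate $x/\pi$, the nodes of valuation greater than 1 form a cluster with the same $Z$. Its $\omega$ counts the zeros of valuation greater than 1.
* **Side discs.** Let $c\in\pi\mathcal O$ be neither zero nor a node. In the coordinate $\zeta=x/c-1$, the nodes and zeros with $v(x-c)>v(c)$ give a regular cluster. This uses $(1+\zeta)^{-Z}\in\mathbb Z_p[[\zeta]]$.

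### 3.1 Integrating the differential

Assume $\kappa\ge1$. Let $h$ be the polynomial of degree less than $N$ with
$$h(x_i)=-\frac{u(x_i)}{x_if'(x_i)}.\tag{6}$$
Put
$$U=f^2(\theta+1-Z)(h/f)=(1-Z)hf+x(h'f-hf').$$
Then $\deg U<2N$. By (5) and (6), $U=u$ and $U'=u'$ at each node. So $U$ is the remainder in the Weierstrass division of $u$ by $f^2$. In particular, $U\in\mathcal O[x]$ and $U\equiv u\pmod{(\pi,x^{2N})}$.

Expand at infinity:
$$h/f=\sum_{i\ge1}\eta_ix^{-i},\qquad U/f^2=\sum_{i\ge1}\gamma_ix^{-i}.$$
Then $(1-Z-i)\eta_i=\gamma_i\in\mathcal O$, and $\gamma_i\equiv u_{2N-i}\pmod\pi$ for $i\le2N$.

**Lemma 4.** *Let $\kappa\ge1$. Put $\delta=v(\kappa!)$ if $K=\mathbb Q_p$, and $\delta=0$ otherwise. Then some $i\in\{1,\dots,N\}$ satisfies*
$$v(Z+i-1)\ge\kappa+\delta+N-i+v(\gamma_i).$$

*Proof.* Take $g=\prod_{k=0}^{\kappa-1}(x-kp)$ if $K=\mathbb Q_p$, and $g=x^\kappa$ otherwise. Then $v(g(c))\ge\kappa+\delta$ for all $c\in\pi\mathcal O$.

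Factor $U=VR$, where $V$ is monic of degree $\omega$ and $R$ takes unit values on $\pi\mathcal O$. Since $gV$ is monic of degree $N$, Lagrange interpolation at the $N+1$ roots $c$ of $xf$ gives
$$1=\sum_c\frac{g(c)}{R(c)}\cdot\frac{U(c)}{(xf)'(c)}.$$
The last factor is $-h(c)$ at a node, and $(1-Z)h(0)$ at $c=0$. Hence $v(h(c))\le-\kappa-\delta$ for some $c\in\pi\mathcal O$.

Now $h=\sum_{i=1}^N\eta_i[x^{-i}f]$, where brackets denote the polynomial part. Since $v(f_k)\ge N-k$, the value of $[x^{-i}f]$ at $c$ has valuation at least $N-i$. So $v(\eta_i)+N-i\le-\kappa-\delta$ for some $i\le N$. Now use $(1-Z-i)\eta_i=\gamma_i$. ∎

**Corollary 5.** *A nonempty regular cluster has $\kappa\le L(N)+1$. If $K=\mathbb Q_2$, it has $N\le2$ when $\omega\le1$, and $N\le4$ when $\omega=2$.*

*Proof.* Assume $\kappa\ge2$. Apply Lemma 4 to the cluster $(1,xu,f)$, whose excess is $\kappa-1$. This gives $v(i)\ge\kappa-1$ for some $i\le N$.

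Over $\mathbb Q_2$ it gives $v(i)\ge\kappa-1+v((\kappa-1)!)+N-i$. If $\kappa\ge3$, then $\omega+\kappa=N\ge2^\kappa$, so $\omega\ge5$. If $\kappa=2$, the inequality rules out $N=3$. ∎

### 3.2 The resonant index

Still assume $\kappa\ge1$. Choose $j\in\{1,\dots,N\}$ maximizing $v(Z+j-1)$, and call it the *index* of the cluster. Then $(Z+j-1)\eta_i\in\mathcal O$ for all $i\le N$. Therefore
$$U^*=f^2(\theta+j)(h/f)=U+(Z+j-1)hf$$
lies in $\mathcal O[x]$ and is congruent to $u$ modulo $(\pi,x^N)$.

The differential $x^{j-1}U^*f^{-2}dx=d(x^jh/f)$ has no residues. So $(1-j,U^*,f)$ is a cluster with the same $N$ and $\omega$. In particular, **Corollary 5 also holds whenever $j=1$.** Moreover, $(j-i)\eta_i\in\mathcal O$ for all $i\ge1$.

Only $\eta_j$ can be large. Remove it by forming the Laurent polynomial
$$H=h-\eta_jx^{-j}f=f\sum_{i\ne j}\eta_ix^{-i}.$$
For every integer $k$,
$$v(H_{-k})-k\ \ge\min_{\substack{1\le i\le N+k\\ i\ne j}}\bigl(N-i+v(\eta_i)\bigr),\qquad\text{where } v(\eta_i)\ge-v(i-j).\tag{7}$$

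For a Laurent polynomial $g$ and real $r$, put $v_r(g)=\min_k(v(g_k)+rk)$. This extends to the Gauss valuation on $K(x)$, and is continuous in $r$. The operator
$$\nabla g=f(\theta+j)(g/f)=\theta g+jg-g\,\theta f/f$$
satisfies $v_r(\nabla g)\ge v_r(g)$ and kills $x^{-j}f$. Put $G=U^*/f=\nabla h=\nabla H$. Since $v_1(U^*)\le\omega$ and $v_1(f)=N$,
$$v_1(H)\le v_1(G)\le-\kappa.\tag{8}$$

**Lemma 6.** *Every nonempty cluster satisfies $\kappa\le(q+2)L+q-1$, where $L=L(N)$.*

*Proof.* We may assume $\kappa>2L$. Write $\eta_jx^{-j}f=a+b$, where $a$ consists of the negative powers and $b$ is a polynomial.

Since $H_{-k}=0$ for $k>j$, (7) gives $v_0(H)\ge-L$. Thus $v_0(a)\ge-L$, and $v_r(h-b)\ge-L$ for all $r\ge0$. By (8), $v_1(a)\le-\kappa$.

Let $r=v(x_j)\ge1$ and $\beta=v_r(a)$. Concavity of $r'\mapsto v_{r'}(a)$ gives
$$\beta\le-\kappa,\qquad v_{r-1}(a)\ge\beta+\kappa-L.$$
By the Newton polygon, the minimum defining $v_r(f)$ is attained both at an exponent less than $j$ and at an exponent at least $j$. So $v_r(b)=v_r(a+b)=\beta$. It follows that
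$$v_{r-1}(G)\ge v_{r-1}(H)\ge\beta+\kappa-L,\qquad v_{r+1}(G)\ge v_{r+1}(h)\ge v_r(h)\ge\beta.$$

We next show that $v_r(G)\le\beta+L$. We have
$$\nabla b=\frac{ab}{a+b}\left(\frac{\theta b}b-\frac{\theta a}a\right).$$
For $r'$ slightly less than $r$, each of $a,b$ has the form $g=cx^k(1+\varepsilon)$ with $v_{r'}(\varepsilon)>0$. Then $\theta g/g=k+\theta\log(1+\varepsilon)$ is a $v_{r'}$-convergent Laurent series with constant term $k$.

So the expression in parentheses has constant term in $\{1,\dots,N\}$, and its valuation $v_{r'}$ is at most $L$. Letting $r'\to r$ gives $v_r(\nabla b)\le\beta+L<-L$. Since $v_r(\nabla(h-b))\ge-L$, the claim follows.

Combining the three estimates,
$$v_{r-1}(G)-2v_r(G)+v_{r+1}(G)\ge\kappa-3L.$$
For a linear factor $x-\rho$, this second difference is always at most 0. It equals $-1$ if $v(\rho)=r$, and $0$ if $v(\rho)$ is any other integer. Hence the left side is at most the number of nodes of valuation $r$, minus the number of zeros of $U^*$ of valuation $r$.

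These nodes lie in $q-1$ side discs of the cluster $(1-j,U^*,f)$. By Corollary 5, $\kappa-3L\le(q-1)(L+1)$. ∎

## 4. Proofs of Theorems 2 and 3

**Proof of Theorem 3.** In the coordinate $y=(1-x)/2$, divide $\mathbb P^1(K)$ into its $q+1$ residue discs. By (4), the discs of $0,1,\infty$ give clusters with exponents $A,B,C$. The other $q-2$ discs, each centred at a point that is not a node, give regular clusters.

Together the clusters contain $n$ nodes and at most $e$ zeros of $W$. With $L=L(n)$, Lemma 6 and Corollary 5 give
$$T+1-n=n-e\le3\bigl((q+2)L+q-1\bigr)+(q-2)(L+1).$$
This is the stated bound. ∎

**Proof of Theorem 2.** Take $p=3$, so that half-integers lie in $\mathbb Z_p$. Suppose the inner products generate a number field that embeds in $K$. In both cases of Section 2, Theorem 3 gives
$$t\le s+(4q+4)L(s)+4q-5.$$
Taking $K=\mathbb Q_3$ proves (a).

In (b) we have $s=d$, and by [MW] we can take $[K:\mathbb Q_3]\le2$. Either $q\le9$ and $L(d)\le\log_3d$, or $q=3$ and $L(d)\le2\log_3d$. Both cases give (b).

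In (c), a fibre has degree $\lfloor d/2\rfloor$, and its characteristic vector lies in the sum of eigenspaces $0$ and $d$ [DMM, §5]. Polynomials of degree less than $d$ lie in the sum of eigenspaces $0,\dots,d-1$. They therefore have the same average on the fibre as on the whole scheme. So the fibre is a $\min(t,d-1)$-design, and the displayed bound applies to it. ∎

## 5. Small clusters over $\mathbb Q_2$

From now on $K=\mathbb Q_2$. By Lemma 4, a cluster with $\omega=0$ and $N=1$ has $Z$ even. We call $(\omega,N,j)$ the *type* of a cluster.

**Lemma 7.** *If $\omega\le2$ and $\kappa\ge2$, then the type appears in this table.*

| $\omega$ | $(N,j)$ |
|---|---|
| 0 | $(2,1),\ (2,2)$ |
| 1 | $(3,2),\ (3,3),\ (4,2),\ (4,4)$ |
| 2 | $(4,j)$ with any $j$; $(5,j)$ with $j\ge2$; $(6,3),\ (6,4),\ (6,5),\ (7,5)$ |

*Moreover:*

*(i) $8$ divides $Z+j-1$. So does $16$, unless $\kappa=2$, $j=N$ and $u_{\omega+2}$ is odd.*

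*(ii) In types $(0,2,1)$ and $(2,7,5)$, the coefficient $u_{\omega+1}$ is odd.*

*(iii) In type $(0,2,2)$, the two nodes have the same valuation.*

*Proof.* Lemma 4 and the choice of $j$ give $8\mid Z+j-1$. Corollary 5 gives the table when $j=1$, so in Steps 1 and 2 we assume $j\ge2$.

All nodes of a given valuation lie in one side disc. By Corollary 5 there are at most four of them. There are at most two, unless $\omega=2$ and both zeros have that valuation.

*Step 1: a finite list.* Let $r=v(x_j)$, and let $l$ be the number of $i\le j$ with $v(x_i)=r$. Put $\Lambda(k)=\max_{1\le i\le k}(i+v(i))$, so that
$$\Lambda(1),\dots,\Lambda(9)=1,3,3,6,6,7,7,11,11.$$
By (7), $v(H_{-k})-k\ge N-j-\Lambda(N-j+l)$ for $k\le l$. The same holds for $k>l$. Indeed, $H_{-k}=-\eta_jf_{j-k}$ for $k\ge1$, and the Newton polygon gives $v(f_{j-k})\ge v(f_{j-l})+k-l$. With (8), we obtain
$$-\kappa\ge v_1(H)\ge N-j-\Lambda(N-j+l).\tag{9}$$
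In particular $N\le\omega+l+\log_2N$, so $N\le9$.

Suppose $l\le2$. For $N-j=0,1,\dots,7$, (9) bounds $\kappa$ by $3,2,4,3,3,2,5,4$ respectively. This leaves only entries of the table and the types
$$(0,3,3),\quad(0,4,2),\quad(1,5,3).$$

Suppose $l\ge3$. Then $\omega=2$, both zeros have valuation $r$, and we may assume $N\ge6$. Zooming $r$ times gives a cluster with $j-l$ nodes and no zeros. By the preceding paragraph $j-l\le4$, so $j\le8$.

If $j-l\ge2$, Lemma 4 for the zoomed cluster gives $i\le j-l$ with $8\mid Z+i-1$. Then $8\mid j-i$, which is impossible. If $j-l=1$, then $Z$ is even and $j$ is odd. Hence $(j,l)$ is $(3,3)$, $(4,4)$ or $(5,4)$. Now (9) leaves only entries of the table and the types
$$(2,8,3),\quad(2,8,4),\quad(2,9,5).$$

*Step 2: excluding the six extra types.* We treat them in the order listed. By zooming, assume $v(x_N)=1$. This cannot lower $\omega$, by Step 1.

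At least two nodes have valuation 1. For type $(0,3,3)$, this holds because (9) forces $l=2$. For the other types, zooming past a single node would produce a type not allowed by Step 1.

All zeros of $u$ have valuation greater than 1. For type $(1,5,3)$, zooming would otherwise give three nodes and no zeros, which has already been excluded. For the last three types, at most five nodes have valuation at least $r$, so $r>1$.

Thus $v(u(x_N))=\omega$ and $v(x_Nf'(x_N))\ge N+1$. Since $H(x_N)=h(x_N)$, (6) gives
$$v_1(H)\le-\kappa-1.$$
In five of the six types the right side of (9) equals $-\kappa$, a contradiction.

The remaining type is $(2,8,4)$. Here four nodes have valuation $r$, two have valuation 1, and the other two have valuation at most $r-1$. So $v(f_0)=v(f_4)+4r\le6r$.

The two zeros of the cluster $(1-j,U^*,f)$ also have valuation $r$. Hence $U^*(0)=4h(0)f_0$ has valuation $2r$, and $v(h(0))\ge-4r-2$. By (7), $v(H_{-k})-k\ge-3$ for $k\le3$. Therefore $\eta_4f_4=h(0)-H_0$ has valuation at least $-4r-2$, and $v(H_{-4})=v(\eta_4f_0)\ge-2$. So $v_1(H)\ge-6=-\kappa$, again a contradiction.

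*Step 3: the additional claims.* We now know that $N\le7$. The integer $i$ of Lemma 4 is congruent to $j$ modulo 8, so it equals $j$. Since $\gamma_N\equiv u_N\pmod 2$, Lemma 4 gives (i).

For $\omega=0$ and $N=2$, equation (5) reads
$$\frac{x_1u'(x_1)}{u(x_1)}=Z+\frac{2x_1}{x_1-x_2},$$
and symmetrically at $x_2$. If $v(x_1)\ne v(x_2)$, this forces $Z$ to be even, proving (iii). If $u_1$ is even, adding the two equations gives $4\mid2Z+2$, so $Z$ is odd. This proves (ii) for type $(0,2,1)$.

In type $(2,7,5)$ we have $l=4$ and $v_1(H)=-5$. This minimum is attained at some $H_{-k}$ with $k\le4$. The terms of (7) with $i\le10$ are at least $-4$, so $v(\eta_{11})=-1$. Thus $-6\eta_{11}$ is odd. It is the coefficient of $x^{-11}$ in $U^*/f^2$, which is congruent to $u_3$ modulo 2. ∎

## 6. Proof of Theorem 1

Assume $s\ge7$. By [BNS] the inner products are rational. Since $X$ carries an association scheme, each of them occurs at every point.

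If $-1$ occurs, then $X=-X$. Then $X$ is a $(2s-1)$-design and is tight, contradicting [BD]. So Section 2 applies with
$$n=s,\qquad A=\tfrac{m+1}2=B+1,\qquad \tau=mx+1,\qquad C=2+e-2s-m.$$
We take $T=2s-1-e$, with $e=1$ in (a) and $e=2$ in (b).

It suffices to prove $s\le5+e$. The bounds on $t$ then follow, because $t\le2s$ and [BD] excludes $(t,s)=(12,6)$.

### 6.1 Even dimension

In the coordinate $\xi=1/(2x)$,
$$\Omega=\text{const}\cdot\xi^{-C}(1-2\xi)^{-1}(1-4\xi^2)^{-B}\,\widetilde W\widetilde f^{-2}\,d\xi.$$
Although $B\notin\mathbb Z_2$, the series $(1+4Y)^{-B}$ has integer coefficients and is congruent to 1 modulo 2. So the disc $v(\xi)>0$ gives a cluster with exponent $C$. Call its parameters $N_\infty,\omega_\infty$.

The disc $v(\xi-1)>0$ gives a regular cluster, with parameters $N_1,\omega_1$. To see this, take an odd centre $c$ and write
$$1-4\xi^2=(1-4c^2)(1+4Y),\qquad Y=\frac{c^2-\xi^2}{1-4c^2}.$$

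The remaining $N_0$ nodes have $x_i\in\mathbb Z_2$. Let $\omega_0$ count the zeros of $W$ with $v(x)\ge0$. Then $\omega_0+\omega_1+\omega_\infty\le e$.

**Claim.** *We have $N_0\le\omega_0+1$, and $N_0=0$ if $\omega_0=0$.*

*Proof.* Let $F,V\in\mathbb Z_2[x]$ be the monic factors of $f,W$ formed from their roots of nonnegative valuation. Rescale $W$ and the $\lambda_i$ by a common constant so that $W/f^2=VR/F^2$, where $R$ is a quotient of polynomials in $1+2\mathbb Z_2[x]$.

For $g\in\mathbb Z_2[x]$, put
$$\phi(g)=\sum_{x_i\in\mathbb Z_2}\lambda_ig(x_i),\qquad \mathcal Pg=\sigma g'+\tau g.$$
By (2), $\phi(\mathcal Pg)$ is the sum of the residues of $gVR/F^2$ at the roots of $F$. This is the coefficient of $x^{2N_0-1}$ in the remainder of $gVR$ modulo $F^2$. It lies in $\mathbb Z_2$, because the denominator of $R$ is invertible in $\mathbb Z_2[x]/(F^2)$.

Since $m$ is even, $\mathcal Pg\equiv g+\sigma g'$ and hence $\mathcal P^2g\equiv g\pmod2$. So the finitely generated module $I=\phi(\mathbb Z_2[x])$ satisfies $I\subseteq\mathbb Z_2+2I$. Therefore $I\subseteq\mathbb Z_2$.

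Taking $g=F/(x-x_i)$ gives $\lambda_iF'(x_i)\in\mathbb Z_2$. By (2),
$$\frac{V(x_i)}{F'(x_i)}=\frac{\sigma(x_i)\lambda_iF'(x_i)}{R(x_i)}\in(x_i^2-1)\mathbb Z_2.$$
If $N_0\ge\omega_0+2$, Lagrange interpolation gives
$$1=\sum_{x_i\in\mathbb Z_2}x_i^{N_0-\omega_0-1}\frac{V(x_i)}{F'(x_i)}.$$
Every term is divisible by $x_i(x_i^2-1)$ and so is even, a contradiction.

Finally, suppose $N_0=1$ and $\omega_0=0$. At that node, the left side of (3) has positive valuation. The right side, $(mx+1)/(x^2-1)$, does not. ∎

Let $e=1$. If $\omega_0=1$, the Claim, Corollary 5 and Lemma 7 give $s=N_0+N_1+N_\infty\le2+2+2$. If $\omega_0=0$, they give $s\le0+2+4$.

Let $e=2$, so that $C$ is even. There are three cases.

* If $\omega_\infty=0$, then $N_\infty\le2$ and $N_0+N_1\le5$.
* If $\omega_\infty=1$, then $N_\infty\le3$, since the index is odd. Also $N_0+N_1\le4$.
* If $\omega_\infty=2$, then $N_0=0$. In both clusters, $u$ is a square modulo 2. Lemma 7(ii) gives $N_1\le1$ and $N_\infty\le6$.

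In each case $s\le7$.

### 6.2 Odd dimension

Now $A,B,C$ are integers. The three residue discs in the coordinate $y=(1-x)/2$ give three clusters, which we label by their exponents.

If $\widetilde W$ is an irreducible quadratic modulo 2, every cluster has $\omega=0$, so $s\le6$. Otherwise $\sum\omega=e$. For each cluster put $z=Z+2N-\omega$. Then
$$z_A+z_B+z_C=2.$$
By (4), each cluster has
$$u\equiv y^\omega(1-y)^{-z'}\pmod2.$$
Here $z'$ belongs to whichever of the other two clusters we choose to place at $y=1$. So $u_{\omega+1}$ is odd exactly when $z'$ is odd, and $u_{\omega+2}$ is odd exactly when $z'\equiv1,2\pmod4$. Lemma 7 gives two rules.

**(R1)** Type $(0,2,1)$ requires both other values of $z$ to be odd.

**(R2)** If $\kappa\ge2$, then $Z\equiv1-j$ and $z\equiv2N-\omega-j+1$ modulo 8. These congruences hold modulo 16, unless $\kappa=2$, $j=N$, and both other values of $z$ are $1$ or $2$ modulo 4.

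#### The case $e=1$

Here $C$ is even, so exactly one exponent is odd.

Suppose the zero of $W$ belongs to the cluster with odd exponent. Then every $z$ is even. By (R1), the other two clusters have at most one node each. So $s\le4+1+1$.

Otherwise the table gives $s\le3+2+2$. Equality requires the types $(1,3,3)$, $(0,2,2)$ and $(0,2,1)$. By (R2), the last has $z\equiv4\pmod{16}$. By (R2) again, the other two have $z\equiv3\pmod{16}$. The sum is then $10$ modulo 16, not 2.

This completes the proof of (a).

#### The case $e=2$

Here $C=5-2s-2A$ is odd. We need one more rule.

**(R3)** Cluster $A$ does not have type $(0,2,2)$.

This follows from the integrality argument of Larman, Rogers and Seidel, as generalized by Nozaki [N]. Apply the Lagrange polynomial $\ell_i(x)=\prod_{k\ne i}(x-x_k)/(x_i-x_k)$ entrywise to the Gram matrix of $X$. The result is $\ell_i(1)I$ plus an adjacency matrix. It is singular, because $\deg\ell_i<s$ and the scheme is cometric. So the rational number
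$$\ell_i(1)=\prod_{k\ne i}\frac{y_k}{y_k-y_i}$$
is an integer. If $y_i$ belonged to a cluster $A$ of type $(0,2,2)$, one factor would have negative valuation by Lemma 7(iii), and all others would be units. This proves (R3).

Suppose $s\ge8$, so that $\kappa_A+\kappa_B+\kappa_C\ge6$.

*Case 1: $\kappa_C\le0$.* Then $\kappa_A+\kappa_B\ge6$. Clusters $A,B$ cannot both have $(\omega,N)=(1,4)$, since one exponent is even. So one has $\omega=2$, $N\in\{6,7\}$ and $3\le j\le5$, and the other has $\omega=0$.

The latter has two nodes. Indeed, if the former has seven nodes, then the latter has odd exponent and so cannot have exactly one. Now $A=B+1$ and (R2) force $j_A=2$ and $j_B=3$. This contradicts (R3).

*Case 2: $\kappa_C=1$.* Since $C$ is odd, $\omega_C\ge1$. Since $\kappa_A+\kappa_B\ge5$, we must have $\omega_C=1$. One of $A,B$ then has $(\omega,N)=(1,4)$ and odd exponent, and the other has type $(0,2,1)$. But $z_C$ is even, contradicting (R1).

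*Case 3: $\kappa_C\ge2$.* Then $j_C$ is even. Write $\{A,B\}=\{P,P'\}$ with $\kappa_P\ge\kappa_{P'}$.

If $\kappa_P\le1$, then $(\omega_C,N_C)=(2,6)$ and $N_A=N_B=1$. This makes both $A$ and $B$ even, which is impossible. So $\kappa_P\ge2$.

Put $\epsilon=1$ if $P=A$, and $\epsilon=0$ otherwise. By (R2), $A\equiv2-j_P-\epsilon\pmod8$. Hence
$$C+j_C-1\equiv-2S\pmod{16},\qquad S=N_{P'}+(N_P-j_P)+\bigl(N_C-\tfrac12j_C\bigr)-\epsilon.$$
By (R2) for cluster $C$, we have $4\mid S$. Also $S>0$, since otherwise $N_{P'}=0$, $N_C=2$ and $j_P=N_P\ge6$, contrary to the table.

The table also bounds the first three terms of $S$.

* If $\omega_P\ge1$, they are at most $2+2\omega_{P'}$, $1+\omega_P$ and $1+2\omega_C$.
* If $\omega_P=0$, the first two are at most $2+\omega_{P'}$ and $1$. The third is at most $1,3,4$ for $\omega_C=0,1,2$.

Either way $S\le7$, so $S=4$. Thus cluster $C$ falls under the exception in (R2):
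$$\kappa_C=2,\qquad j_C=N_C,\qquad z_P,z_{P'}\equiv1\text{ or }2\pmod4.$$
A cluster with $(\omega,N)=(0,2)$ has $z\equiv3$ or $4\pmod8$, so neither $P$ nor $P'$ is of this kind. In particular $\omega_P\ge1$. Since $\omega_C=j_C-2$ is even, we get $\omega_C=0$ and $N_C=2$. Therefore
$$N_P+N_{P'}\ge6,\qquad N_{P'}+N_P-j_P=3+\epsilon.$$

Suppose $\omega_P=1$. The condition on $z_P$ forces $(N_P,j_P)=(4,2)$. Then $P=A$, $N_B=2$, $\omega_B=1$ and $B\equiv-2\pmod8$. But Lemma 4 for cluster $B$ requires $4\mid B$ or $2\mid B+1$, a contradiction.

Suppose $\omega_P=2$, so that $N_{P'}\le1$. If $N_{P'}=0$, then $(N_P,j_P)=(6,3)$ and $z_P\equiv0\pmod8$. If $N_{P'}=1$, then $P'$ has even exponent, so $j_P$ is even. Then $(N_P,j_P)$ is $(5,2)$ or $(6,4)$, and $z_P\equiv7\pmod8$. Both outcomes contradict the condition on $z_P$.

Hence $s\le7$, and Theorem 1 is proved. ∎

## 7. What remains open

We do not exclude $(t,s)=(12,7)$, and we do not classify the sharp configurations of strength at most 11. Theorem 2 does not give an absolute bound on the strength of all cometric schemes. The Bannai–Ito conjecture itself is not settled here.
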